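\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Rd}{R_{\mathrm{dep}}}
\newcommand{\Ri}{R_{\mathrm{ind}}}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\begin{document}
\title[Serial dependence and incidental parameters]{The cost of serial dependence in the incidental parameters problem under misspecification}
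\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper studies panels with $n$ individuals and $T$ periods in which each individual follows its own unknown stationary process and no model is assumed correct. We show that the incidental parameters problem in such panels reduces to the problem with conditionally independent periods. Suppose the individual processes are geometrically ergodic hidden Markov processes with summable maximal correlations. Then, for every continuous functional of the individual's distribution and every $n$, the minimax risk for its population average is at most a constant times the risk in an independent panel of length proportional to $T$, plus a term exponentially small in $T$. Under geometric $\beta$-mixing alone the equivalent length is of order $T/\log T$, and this order is sharp. The reduction uses one system of signed weights on the time axis, which depends on neither the functional nor the dynamics. As an application, we obtain centered normal inference on the pseudo-true parameter of misspecified nonlinear dynamic fixed effects models with bounded analytic criteria whenever $T/\log n\to\infty$ in the Markov case. The clustered covariance matrix estimator and the cross section bootstrap remain valid, and the order $\log n$ cannot be reduced.
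\end{abstract}

\maketitle

\section{Introduction}

A fixed effects (FE) estimator learns about each individual from only $T$ observations, and the resulting bias does not average out over the $n$ individuals \citep{NS48}. When the periods are independent given the individual effect, the limits of bias correction are well understood. Every polynomial of degree $T$ in the individual's distribution has an unbiased estimator \citep{H48}, so the problem becomes one of polynomial approximation. This leads to sharp rates in particular problems \citep{TKV17,VKVK19} and to a general characterization of minimax risks \citep{PW19}.

Economic panels are serially dependent, and under misspecification the form of the dependence is unknown. \cite{GK14} studied the linear FE estimator in this situation. They interpreted its limit as a pseudo-true parameter and proved that, after a jackknife correction, clustered standard errors and the cross section bootstrap are valid if $n/T^{3}\to0$ or $n/T^{4}\to0$, according to the degree of misspecification. Their work raises a general question: how much can be learned from a panel of given dimensions when neither the model nor the dynamics is known?

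This paper has two goals. The first is to answer that question for all functionals at once, by comparison with the independent case. Let $\Rd(n,T)$ be the minimax risk for the population average of a functional of the individual's stationary distribution when the dynamics are unknown and differ across individuals. Let $\Ri(n,T)$ be the same risk when periods are conditionally independent. For geometrically ergodic hidden Markov dynamics with summable maximal correlations, we prove that
\begin{equation}
\Ri(n,T)\le \Rd(n,T)\le C\Ri(n,\lfloor\eta T\rfloor)+Ce^{-\eta T}
\label{intro}
\end{equation}
for every continuous functional bounded by one. The constants $C,\eta>0$ do not depend on the functional, the (compact) sample space, $n$ or $T$. Unknown dynamics therefore cost only a constant fraction of the periods. Without Markov structure, under geometric $\beta$-mixing, the upper bound holds with $T/\log T$ in place of $T$, and the logarithm is necessary.

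The proof is constructive. It converts any statistic of $\eta T$ independent observations into a statistic of $T$ dependent observations whose mean is the same up to an exponentially small error and whose variance is comparable.

The second goal is inference. For nonlinear FE estimation with a bounded analytic criterion, we construct a bias corrected estimator that is asymptotically equivalent to the infeasible estimator which knows the pseudo-true individual effects. In the Markov case it requires only $T/\log n\to\infty$. The convergence rate is $(nT)^{-1/2}$ or $n^{-1/2}$, and clustered inference is valid without knowing which applies.

Existing corrections either remove finitely many powers of $1/T$ or rely on a correct model. \cite{HN04}, \cite{HK11} and \cite{AH16} remove the leading term. The split-panel jackknife of \cite{DJ15} removes any fixed number of terms, and \cite{OY19} applied it to model-free heterogeneous dynamics. Orthogonal moments of order $q$ permit $n=o(T^{q})$ in likelihood models \citep[see][]{BJW26}. All of these require $n$ to be polynomial in $T$. \cite{BDPW26} obtained exponentially small bias for average effects, but they assume that the conditional outcome probabilities are known and exclude feedback to the covariates. We know of no earlier reduction of the type (\ref{intro}). Our results concern rates; the constants are large, and we do not propose the estimator for small samples.

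Section \ref{sec: setting} describes the parameters of interest. Section \ref{sec: main} contains the reduction, and Section \ref{sec: inference} treats inference. Section \ref{sec: examples} gives two examples showing sharpness, and Section \ref{sec: conclusion} concludes. Proofs are in the Appendix.

{\bf Notation}: Write $[T]=\{1,\dots,T\}$, $(m)_{k}=m!/(m-k)!$ and $z^{\otimes2}=zz'$. For a probability measure $P$, $P^{m}$ is its $m$-fold product and $Pf=\int fdP$. For a signed measure, $\|\cdot\|$ is the total mass of its absolute value and $\Sym$ denotes averaging over permutations of coordinates. For $t\in[T]^{k}$, $Z_{t}=(Z_{t_{1}},\dots,Z_{t_{k}})$.

{\bf Note on constants}: $C$ and $\eta$, with or without subscripts, are positive constants that depend only on the constants in the stated conditions and may change between occurrences. The results of Section \ref{sec: main} are nonasymptotic.

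\section{Pseudo-true parameters and the independent benchmark}
\label{sec: setting}

We observe $Z_{it}$ for $i\in[n]$ and $t\in[T]$. The vector $Z_{it}$ may contain the outcome, the regressors and any fixed number of their lags. Given an unobserved individual effect $c_{i}$, the process $\{Z_{it}\}_{t}$ is stationary with marginal distribution $P_{i}$. Many parameters that remain meaningful under misspecification are built from averages
\begin{equation}
\E[\varphi(P_{i})],
\label{target}
\end{equation}
where $\varphi$ is a known functional.

{\em Example 1}. Linear FE regression. The pseudo-true parameter of \cite{GK14} is $\E[\Var(x_{it}\mid c_{i})]^{-1}\E[\mathrm{Cov}(x_{it},y_{it}\mid c_{i})]$. Both expectations have the form (\ref{target}) with $\varphi$ quadratic.

{\em Example 2}. Nonlinear FE estimation. For a criterion $\ell(z;\theta,\alpha)$, such as a dynamic probit log likelihood, the pseudo-true parameter maximizes (\ref{target}) over $\theta$, with $\varphi(P)=\max_{\alpha}P\ell(\cdot;\theta,\alpha)$.

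{\em Example 3}. Distribution of heterogeneity. The law of the individual mean $P_{i}w$ of a variable $w(Z_{it})$ is described by the functionals $\varphi(P)=\psi(Pw)$ with $\psi$ Lipschitz. These need not be smooth.

A {\em kernel of order $m$} is a bounded, measurable, symmetric function $h(z_{1},\dots,z_{m})$. With $m$ conditionally independent periods, one estimates (\ref{target}) by choosing a kernel with $P^{m}h\approx\varphi(P)$ and averaging it over individuals.

The standard way to imitate this under geometric mixing is to keep every $g$-th observation \citep[see, e.g.,][]{Y94}. The resulting error decays exponentially in $g$, but it is a bias shared by all individuals. Making it smaller than $n^{-1/2}$ takes $g$ of order $\log n$. Only about $T/\log n$ periods then remain, which is a bounded number when $T\asymp\log n$. The method also says nothing about identification, where $n$ is infinite. The reduction below has no loss that depends on $n$.

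\section{Equivalence of dependent and independent panels}
\label{sec: main}

We impose (A1) and one of (A2) and (A2$'$). The constants $\kappa\ge1$ and $\rho\in(0,1)$ are common to all individuals.

\begin{description}
\item[(A1)] $Z_{it}$ takes values in a Polish space $\cZ$. The collections $(c_{i},\{Z_{it}\}_{t\in\mathbb{Z}})$ are i.i.d. over $i$, and $\{Z_{it}\}_{t}$ is stationary given $c_{i}$.
\item[(A2)] Given $c_{i}$, $Z_{it}$ is a measurable function of the state at time $t$ of a stationary Markov chain on a Polish space. Its transition kernel $\Gamma$ and invariant law $\pi$ satisfy, for some function $V\ge1$ with $\pi V\le\kappa$,
\[
\int V(y)\,|\Gamma^{k}(x,\cdot)-\pi|(dy)\le\kappa\rho^{k}V(x)\quad\text{for all $x$ and $k\ge1$}.
\]
Moreover $\sum_{k\ge1}\lambda(k)\le\kappa$, where $\lambda(k)$ is the maximal correlation between functions of $Z_{i0}$ and of $Z_{ik}$ given $c_{i}$.
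\item[(A2$'$)] Given $c_{i}$, the $\beta$-mixing coefficients of $\{Z_{it}\}_{t}$ satisfy $\beta(k)\le\kappa\rho^{k}$ for all $k\ge1$.
\end{description}

In (A2) the state need not be observed, and the state space, the kernel and $V$ may all depend on $c_{i}$. The condition covers uniformly ergodic chains and stable Gaussian autoregressions. It places no restriction on feedback from outcomes to regressors.

Fix any $\zeta\ge2$. Define the effective length $T_{*}$ and a remainder $\delta_{T}$ by
\[
(T_{*},\delta_{T})=
\begin{cases}
(T,\ e^{-\eta\sqrt{T}}) & \text{under (A2)},\\
(T/\log T,\ T^{-\zeta}) & \text{under (A2$'$)},
\end{cases}
\]
where $T\ge16$ and $\eta$ is the constant of Theorem \ref{thm1}.

We now construct the weights, for $1\le m\le T/16$, in three steps.

{\em Step 1: admissible dates.} Let $\gamma=1/\{4(\lceil\log_{2}T\rceil+1)\}$. Delete the last $\lfloor\gamma T\rfloor$ elements of $[T]$. Then, recursively, take each remaining interval with $L\ge2$ elements and delete $\lfloor\gamma L\rfloor$ central elements, leaving a left and a right interval whose sizes differ by at most one. Stop at single points. Let $\cC$ be the set that remains, and let $\cC_{\omega}$ be its cyclic shift by $\omega\in[T]$.

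{\em Step 2: random dates.} Given $\omega$, draw $\tau_{1},\dots,\tau_{4m}$ successively, with $\tau_{j}$ uniform on
\begin{equation}
\{t\in\cC_{\omega}:|t-\tau_{l}|\ge T/(8j)\ \text{for all}\ l<j\}.
\label{allowed}
\end{equation}

{\em Step 3: signed weights on the labels.} Define signed measures $a_{k}$ on $\mathbb{N}^{k}$ as follows. Let $a_{0}=1$ and let $a_{1}$ be the unit mass at $1$. For $j\ge1$ and $l\le2^{j}$, let $b_{j,l}$ be the uniform distribution on $l$-tuples of distinct elements of $\{2^{j},\dots,2^{j+1}-1\}$. Expand the polynomial
\begin{equation}
p_{j,k}(x,y)=\sum_{u=0}^{k\wedge2^{j-1}}\binom{k}{u}(x-y)^{u}y^{k-u}=\sum_{l=0}^{k\wedge2^{j-1}}e_{j,k,l}\,x^{l}y^{k-l},
\label{poly}
\end{equation}
and set
\begin{equation}
a_{k}=\sum_{l}e_{j,k,l}\Sym(a_{l}\otimes b_{j,k-l}),\qquad 2^{j-1}<k\le2^{j}.
\label{ak}
\end{equation}

Finally, for $k\le m$ and $t\in[T]^{k}$, put
\[
\nu_{k}^{\omega}(t)=\sum_{l\in\mathbb{N}^{k}}a_{k}(l)\,\Pr(\tau_{l_{1}}=t_{1},\dots,\tau_{l_{k}}=t_{k}\mid\omega).
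\]

\begin{lemma}
\label{lem1}
The construction is well defined, and for $1\le k\le m$:
(i) $\nu_{k}^{\omega}$ is symmetric, sums to one, and has marginal $\nu_{k-1}^{\omega}$;
(ii) $|\nu_{k}^{\omega}(t)|\le(108/T)^{k}$;
(iii) if $\nu_{k}^{\omega}(t)\ne0$, the coordinates of $t$ lie in $\cC_{\omega}$ and are at least $T/(32k)$ apart;
(iv) $T^{-1}\sum_{\omega}\nu_{1}^{\omega}$ is uniform on $[T]$.
\end{lemma}

The point is that the separation in (iii) depends on $k$ and not on $m$. Even when $m$ is proportional to $T$, the net weight on every pair of dates closer than $T/64$ is zero. Nonnegative weights with this property would force $m\le64$.

For a kernel $h$ of order $m$ and a series $Z_{1},\dots,Z_{T}$, define
\[
U_{T}h=\frac{1}{T}\sum_{\omega\in[T]}\sum_{t\in[T]^{m}}\nu_{m}^{\omega}(t)\,h(Z_{t}).
\]
Let $|h|_{1}=\sup_{Q}|Q^{m}h|$ and $|h|_{2}=\sup_{Q}(Q^{m}h^{2})^{1/2}$, where $Q$ ranges over all distributions on $\cZ$. Then $|h|_{1}\le|h|_{2}\le\|h\|_{\infty}$.

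\begin{theorem}
\label{thm1}
There are $C,\eta>0$, depending only on $(\kappa,\rho,\zeta)$, such that the following holds. Let $\{Z_{t}\}$ be a stationary process with marginal $P$ that satisfies (A2) or (A2$'$), and let $h$ be a kernel of order $m\le\eta T_{*}$. Then
\begin{align}
|\E[U_{T}h]-P^{m}h|&\le Ce^{-\eta T_{*}}|h|_{1},\label{bias}\\
\E[(U_{T}h-P^{m}h)^{2}]&\le C\frac{m}{T_{*}}\Var_{P^{m}}(h)+C\delta_{T}|h|_{2}^{2}.\label{variance}
\end{align}
If $h=m^{-1}\sum_{l=1}^{m}f(z_{l})$, then $U_{T}h=T^{-1}\sum_{t=1}^{T}f(Z_{t})$.
\end{theorem}

For independent data the ordinary $U$-statistic is unbiased and has variance at most $(m/T)\Var_{P^{m}}(h)$. Theorem \ref{thm1} nearly recovers both properties under unknown dependence, with no smoothness condition on $h$. Its last assertion is what preserves asymptotic variances in Section \ref{sec: inference}.

We turn to minimax risks. Given a class $\cP$ of distributions on $\cZ$ and a functional $\varphi$ on $\cP$, let
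\[
\Rd(n,T)=\inf_{\hat{\varphi}}\sup\ \big(\E[(\hat{\varphi}-\E[\varphi(P_{i})])^{2}]\big)^{1/2}.
\]
The infimum is over all estimators based on the $n\times T$ panel. The supremum is over all panels with $P_{i}\in\cP$ that satisfy (A1) and the chosen one of (A2), (A2$'$). Define $\Ri(n,T)$ in the same way, with the supremum restricted to panels that are i.i.d. over $t$ given $c_{i}$. The following is the main result.

\begin{theorem}
\label{thm2}
Let $\cZ$ be a compact metric space, let $\cP$ be weakly closed, and let $\varphi$ be weakly continuous on $\cP$. Suppose that either (a) $\cP$ consists of all distributions on $\cZ$, or (b) $n\le1/\delta_{T}$. Then, whenever $\eta T_{*}\ge1$,
\[
\Ri(n,T)\le\Rd(n,T)\le C\Ri(n,\lfloor\eta T_{*}\rfloor)+Ce^{-\eta T_{*}}\|\varphi\|_{\infty}.
\]
The constants depend only on $(\kappa,\rho,\zeta)$. In case (b) the last term may be dropped.
\end{theorem}

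Case (a) is the model-free setting, and it has no restriction on $n$. Case (b) allows any closed model for the marginals; under (A2) it permits $n$ up to $e^{\eta\sqrt{T}}$. In both cases every upper bound for independent panels, however it was obtained, carries over to dependent panels.

The bound (\ref{bias}) also gives identification results. For Example 3 we have the following.

\begin{corollary}
\label{cor1}
Let $w:\cZ\to[-1,1]$ be measurable. If two panels satisfying (A1) and (A2) give the same law to $(Z_{i1},\dots,Z_{iT})$, then the $1$-Wasserstein distance between their laws of $P_{i}w$ is at most $C/T$.
\end{corollary}

The distribution of individual time averages achieves only $T^{-1/2}$ in general. The order $1/T$ is optimal even for conditionally independent binary data \citep{TKV17}.

\begin{remark}[Initial conditions]
Under (A2), suppose the chain starts from any law under which $V$ has mean at most $\kappa$. The last $\lfloor T/2\rfloor$ observations are then within $C\rho^{T/2}$ of stationarity in total variation. Since $|U_{T}h|\le C^{m}|h|_{1}$ by Lemmas \ref{lem1} and \ref{lemA2}, the bounds (\ref{bias}) and (\ref{variance}) hold, with other constants, for the statistic computed from those observations.
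\end{remark}

\begin{remark}[Relation with $U$-statistics for dependent data]
\cite{Y76}, \cite{FMPV11} and \cite{H16} study equally weighted $U$-statistics of fixed order. Their bias is in general of order $1/T$ already for $m=2$. The Cantor-type set in Step 1 is borrowed from \cite{MPR09}, who used such sets to prove Bernstein inequalities. It is needed here only under (A2$'$).
\end{remark}

\begin{remark}[Relation with \cite{PW19}]
To pass from Theorem \ref{thm1} to Theorem \ref{thm2} we use the fact that averages of kernels are minimax up to constants in independent panels. This duality is due to \cite{PW19}, building on \cite{DL91}. We prove the version we need in Lemma \ref{lemA3}.
\end{remark}

\section{Inference}
\label{sec: inference}

\subsection{Bias correction}

We return to Example 2. Let $\mu_{i}(\theta,\alpha)=P_{i}\ell(\cdot;\theta,\alpha)$. The criterion need not be a correctly specified likelihood.

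\begin{description}
\item[(B1)] $\Theta\subset\mathbb{R}^{p}$ and $\cA\subset\mathbb{R}^{q}$ are compact and convex with nonempty interiors. The real function $\ell$ on $\cZ\times\Theta\times\cA$ is measurable, and $\ell(z;\cdot,\cdot)$ extends holomorphically to a fixed complex neighborhood of $\Theta\times\cA$, on which it is bounded uniformly in $z$.
\item[(B2)] There is a known $b>0$ such that, almost surely, for each $\theta\in\Theta$ there is $\alpha_{i}(\theta)\in\cA$ at distance at least $b$ from the boundary of $\cA$ with
\[
\mu_{i}(\theta,\alpha)\le\mu_{i}(\theta,\alpha_{i}(\theta))-b\|\alpha-\alpha_{i}(\theta)\|^{2}\quad\text{for all }\alpha\in\cA.
\]
\item[(B3)] $\Phi(\theta)=\E[\mu_{i}(\theta,\alpha_{i}(\theta))]$ has a unique maximizer $\theta_{0}$, which is interior to $\Theta$, and $A=-\nabla^{2}\Phi(\theta_{0})$ is nonsingular.
\end{description}

Condition (B1) holds for least squares, logit, probit and Poisson criteria with bounded data. Condition (B2) makes the pseudo-true individual effects uniformly well identified. Below, $\partial$ stands for any partial derivative in $\theta$ of order between $0$ and $p+3$, and constants may also depend on $\ell,\Theta,\cA$ and $b$. We first solve the problem for independent periods.

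\begin{lemma}
\label{lem2}
Under (B1) and (B2), for all large $m$ there are kernels $h_{\theta}$ of order $m$, smooth in $\theta$ and not depending on the data generating process, such that, uniformly in $\theta\in\Theta$ and almost surely:
(i) $|\partial h_{\theta}|_{2}\le C$;
(ii) $|P_{i}^{m}\partial h_{\theta}-\partial[\mu_{i}(\theta,\alpha_{i}(\theta))]|\le Ce^{-\eta m}$;
(iii) $P_{i}^{m}\{\partial h_{\theta}-m^{-1}\sum_{l=1}^{m}\partial[\ell(z_{l};\theta,\alpha_{i}(\theta))]\}^{2}\le C/m^{2}$.
\end{lemma}

The kernel, given in (\ref{kernel}), estimates without bias the terms of a Taylor series around a pilot estimate. This device is standard in functional estimation with independent data \citep{ZLZ21,KL23,CK26}.

Let $\hat{\Phi}_{i}(\theta)$ be $U_{T}h_{\theta}$ computed from the series of individual $i$. The bias corrected estimator $\tilde{\theta}$ maximizes $n^{-1}\sum_{i}\hat{\Phi}_{i}(\theta)$ over $\Theta$.

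\subsection{Clustered covariance matrix estimator and cross section bootstrap}

Let $s_{it}$ be the gradient of $\theta\mapsto\ell(Z_{it};\theta,\alpha_{i}(\theta))$ at $\theta_{0}$, and let $\bar{s}_{i}=T^{-1}\sum_{t}s_{it}$. Following \cite{GK14}, put $d_{nT}=nT$ if $\E[s_{it}\mid c_{i}]=0$ almost surely, and $d_{nT}=n$ otherwise. Let $\Sigma=\lim(d_{nT}/n)\Var(\bar{s}_{i})$. This is the long-run covariance matrix of $s_{it}$ in the first case and $\Var(\E[s_{it}\mid c_{i}])$ in the second. Define
\[
\hat{A}=-\frac{1}{n}\sum_{i=1}^{n}\nabla^{2}\hat{\Phi}_{i}(\tilde{\theta}),\qquad
\hat{\Sigma}_{nT}=\frac{1}{n^{2}}\sum_{i=1}^{n}\{\nabla\hat{\Phi}_{i}(\tilde{\theta})\}^{\otimes2}.
\]
Let $w_{ni}$ be the number of times individual $i$ appears in a resample of $n$ individuals drawn with replacement. Let $\tilde{\theta}^{*}$ maximize $\sum_{i}w_{ni}\hat{\Phi}_{i}(\theta)$, and let $\Pr_{W}$ denote probability given the data.

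\begin{theorem}
\label{thm3}
Suppose that (A1), one of (A2) and (A2$'$), and (B1)--(B3) hold, and that $\Sigma$ is nonsingular. Let $n\to\infty$ with $T_{*}/\log n\to\infty$, and choose $m$ with $m/\log(nT)\to\infty$ and $m/T_{*}\to0$. Then
\[
\sqrt{d_{nT}}(\tilde{\theta}-\theta_{0})=A^{-1}\frac{\sqrt{d_{nT}}}{n}\sum_{i=1}^{n}\bar{s}_{i}+o_{\Pr}(1)\stackrel{d}{\to}N(0,A^{-1}\Sigma A^{-1}).
\]
Moreover $\hat{A}\stackrel{\Pr}{\to}A$, $d_{nT}\hat{\Sigma}_{nT}\stackrel{\Pr}{\to}\Sigma$, and
\[
\sup_{x\in\mathbb{R}^{p}}\big|\Pr_{W}\{\sqrt{d_{nT}}(\tilde{\theta}^{*}-\tilde{\theta})\le x\}-\Pr\{N(0,A^{-1}\Sigma A^{-1})\le x\}\big|\stackrel{\Pr}{\to}0.
\]
\end{theorem}

Under (A2), Wald tests based on $\hat{A}^{-1}\hat{\Sigma}_{nT}\hat{A}^{-1}$ and bootstrap intervals are therefore valid for any $n=e^{o(T)}$. Neither requires knowledge of $d_{nT}$, $\kappa$ or $\rho$. The limit distribution is that of the infeasible estimator which knows the functions $\alpha_{i}(\cdot)$, so the correction does not inflate the asymptotic variance.

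\section{Examples showing sharpness}
\label{sec: examples}

The first example has rare shocks that persist for about $\log T$ periods. It shows that under (A2$'$) the length $\eta T/\log T$ in Theorem \ref{thm2} cannot be replaced by a large multiple of $T/\log T$.

\begin{proposition}
\label{prop1}
Consider (A2$'$) with any $\kappa\ge1$ and $\rho\in(0,1)$. There is $C_{0}$ such that, for all large $T$, there are a finite set $\cZ$ and a continuous functional $0\le\varphi\le1$ on all distributions on $\cZ$ with
\[
\Ri(n,\lceil C_{0}T/\log T\rceil)\le n^{-1/2}\quad\text{and}\quad\Rd(n,T)\ge1/4\qquad\text{for all }n\le2^{\sqrt{T}}.
\]
\end{proposition}

The second example concerns Theorem \ref{thm3}. Let $Z_{it}$ be conditionally i.i.d. Bernoulli with mean $c_{i}\in[1/4,3/4]$. Let $\Theta=\cA=[1,5]$ and $\ell(z;\theta,\alpha)=\theta(2\alpha-z\alpha^{2})-\theta^{2}/2$. Then (B1)--(B3) hold with $b=1/4$, $\alpha_{i}(\theta)=1/c_{i}$, $A=1$ and $\theta_{0}=\E[1/c_{i}]$. A standard moment matching argument gives the following.

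\begin{proposition}
\label{prop2}
For every $T$ there are two distributions of $c_{i}$ that give the same law to the data and whose values of $\theta_{0}$ differ by at least $(4e)^{-T-1}$. Hence an estimator with uniform root mean squared error $O(n^{-1/2})$ requires $T\ge\log n/\{2\log(4e)\}-O(1)$.
\end{proposition}

\section{Concluding remarks}
\label{sec: conclusion}

We have shown that a panel with unknown, heterogeneous, geometrically ergodic dynamics is as informative about population averages as an independent panel of proportional length, up to constants and an exponentially small term. Under geometric $\beta$-mixing the loss in length is a factor of order $\log T$. In the Markov case, the misspecification-robust inference of \cite{GK14} then extends to nonlinear models and to panels of almost exponential width.

Several questions remain. \cite{GK14} allow polynomial $\alpha$-mixing and unbounded data, so our conditions do not contain theirs. We do not know whether Theorem \ref{thm2} holds for every closed class $\cP$ without a bound on $n$. Finally, weights with the properties of Lemma \ref{lem1} and small constants would be needed for empirical use.

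\appendix

\section{Proofs for Section \ref{sec: main}}

\subsection{Proof of Lemma \ref{lem1}}

{\bf The dates.} Step 1 has at most $\lceil\log_{2}T\rceil+1$ rounds, each deleting at most $\gamma T$ points. Hence $|\cC|\ge3T/4$. The constraints in (\ref{allowed}) exclude at most $(j-1)\{T/(4j)+1\}\le T/4+4m\le T/2$ points, so at least $T/4$ remain. By successive conditioning, for distinct labels $l_{1},\dots,l_{k}$,
\begin{equation}
\Pr(\tau_{l_{1}}=t_{1},\dots,\tau_{l_{k}}=t_{k}\mid\omega)\le(4/T)^{k}.
\label{spread}
\end{equation}
If these labels are below $4k$, the dates are at least $T/(32k)$ apart.

{\bf The labels.} Summing out one coordinate of $\Sym(a_{l}\otimes b_{j,k-l})$ gives, by induction on $j$,
\[
\frac{l}{k}\Sym(a_{l-1}\otimes b_{j,k-l})+\frac{k-l}{k}\Sym(a_{l}\otimes b_{j,k-l-1}).
\]
This is the action of $k^{-1}(\partial_{x}+\partial_{y})$ on $x^{l}y^{k-l}$. From (\ref{poly}), $k^{-1}(\partial_{x}+\partial_{y})p_{j,k}=p_{j,k-1}$, and $p_{j,k}=x^{k}$ for $k=2^{j-1}$. Hence $a_{k}$ has marginal $a_{k-1}$, which proves (i).

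By induction, $a_{k}$ in (\ref{ak}) is supported on tuples of distinct labels below $2^{j+1}<4k$. This proves (iii). Next, $\sum_{l}|e_{j,k,l}|\le3^{k}$. Thus $A_{j}=\max_{k\le2^{j}}\|a_{k}\|$ satisfies $A_{0}=1$ and $A_{j}\le3^{2^{j}}A_{j-1}$, so $A_{j}\le3^{2^{j+1}}$. For $2^{j-1}<k\le2^{j}$ we get $\|a_{k}\|\le3^{k}A_{j-1}\le27^{k}$, which with (\ref{spread}) proves (ii). Finally, $\nu_{1}^{\omega}$ is uniform on $\cC_{\omega}$, which gives (iv). \qed

\medskip

We record one more property of Step 1. For $x<y$ in $\cC_{\omega}$,
\begin{equation}
\text{two consecutive elements of $\cC_{\omega}\cap[x,y]$ differ by at least $\gamma(y-x)$.}
\label{porous}
\end{equation}
If the shift reverses the order of the preimages of $x$ and $y$, then $[x,y]$ contains the block deleted first, which gives a difference of at least $\lfloor\gamma T\rfloor+1$. Otherwise take the interval, of size $L>y-x$, at which the two preimages were separated. It gives a difference of at least $\lfloor\gamma L\rfloor+1$.

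\subsection{Auxiliary lemmas}

\begin{lemma}
\label{lemA1}
Let $\{Z_{t}\}$ satisfy (A2) or (A2$'$), and let $G>0$. Let $B_{1},\dots,B_{u}\subset\cC_{\omega}$ be sets of one or two dates, called clusters, listed from left to right. Suppose each has diameter below $G$ and distinct clusters are at least $G$ apart. Then the joint law of the observations at these dates is a sum of at most $2^{u}$ terms $\bigotimes_{I}\Delta_{I}$. In each term, $I$ runs over the blocks of a partition of $[u]$ into intervals, and $\Delta_{I}$ is a signed measure on the coordinates of the clusters in $I$. If $|I|=1$, $\Delta_{I}$ is the law of that cluster. Otherwise
\[
\|\Delta_{I}\|\le(Ce^{-\eta_{1}GT_{*}/T})^{|I|}.
\]
\end{lemma}

\begin{proof}
Under (A2), write the joint law of the states as $\pi$ followed by a product of kernels $\Gamma^{d}$. For each gap $d\ge G$ between successive clusters, substitute $\Gamma^{d}=\pi+(\Gamma^{d}-\pi)$ and expand. Each term factorizes at the gaps where $\pi$ was chosen. Within a block $I$, integrate from right to left, using $V\ge1$, $\Gamma^{d}V\le2\kappa V$ inside clusters, and (A2) between them. For $|I|\ge2$ this gives
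\[
\|\Delta_{I}\|\le\kappa(2\kappa)^{|I|}(\kappa\rho^{G})^{|I|-1}\le(2\kappa^{2}\rho^{G/2})^{|I|}.
\]
Passing from states to observations does not increase the norm.

Under (A2$'$), let $I$ be an interval of at least two clusters. We claim that its widest gap between successive clusters is at least $\gamma G(|I|-1)$. Apply (\ref{porous}) to the last date $x$ of the first cluster and the first date $y$ of the last, noting that $y-x\ge G(|I|-1)$. If the resulting gap of $\cC_{\omega}$ lies between clusters, the claim follows. If it lies inside a cluster, it is shorter than $G$ and hence than every gap between clusters, and the claim follows again.

Cut $I$ at its widest gap. The law on $I$ is the product of the laws of the two parts plus a signed measure $\Delta_{I}$ with
\[
\|\Delta_{I}\|\le2\kappa\rho^{\gamma G(|I|-1)}\le(2\kappa\rho^{\gamma G/2})^{|I|}.
\]
Start with $I=[u]$ and repeat within the two factors of the product. Each partition arises at most once. Since $\gamma\ge\eta/\log T$, the lemma follows.
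\end{proof}

For a kernel $h$ of order $m$, define the Hoeffding kernels
\[
h_{k}(z_{1},\dots,z_{k})=\{(\delta_{z_{1}}-P)\otimes\dots\otimes(\delta_{z_{k}}-P)\otimes P^{m-k}\}h,
\]
where $\delta_{z}$ is the unit mass at $z$. Then $h(z)=\sum_{S\subset[m]}h_{|S|}(z_{S})$ at every point, and $\|h_{k}\|_{\infty}\le2^{k}\|h\|_{\infty}$. Each $h_{k}$ is degenerate, meaning that it integrates to zero against $P$ in any one argument. Also $\Var_{P^{m}}(h)=\sum_{k\ge1}\binom{m}{k}P^{k}h_{k}^{2}$.

\begin{lemma}
\label{lemA2}
(i) $\|h\|_{\infty}\le(2e)^{m}|h|_{1}$. (ii) If $k=j+r\le m$, then
\[
M_{k,j}^{2}:=\sup_{x\in\cZ^{j}}P^{r}h_{k}(x,\cdot)^{2}\le(4e^{2})^{j}\binom{m-j}{r}^{-1}|h|_{2}^{2}.
\]
\end{lemma}

\begin{proof}
(i) By polarization, $h(z)=(m!)^{-1}\sum_{S\subset[m]}(-1)^{m-|S|}(\sum_{l\in S}\delta_{z_{l}})^{m}h$. Each of the $2^{m}$ summands is at most $m^{m}|h|_{1}$ in absolute value, and $m^{m}/m!\le e^{m}$.

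(ii) For $y\in\cZ^{j}$, let $Q=m^{-1}\sum_{l\le j}\delta_{y_{l}}+(1-j/m)P$. Expanding $Q^{m}$ and keeping the terms that use each $\delta_{y_{l}}$ exactly once,
\[
|h|_{2}^{2}\ge\frac{(m)_{j}}{m^{j}}\Big(1-\frac{j}{m}\Big)^{m-j}P^{m-j}h(y,\cdot)^{2}\ge e^{-2j}P^{m-j}h(y,\cdot)^{2}.
\]
Let $g_{x}$ be the kernel of order $m-j$ obtained by integrating the first $j$ arguments of $h$ against $\bigotimes_{l}(\delta_{x_{l}}-P)$. By Minkowski's inequality, $P^{m-j}g_{x}^{2}\le(4e^{2})^{j}|h|_{2}^{2}$. The $r$-th Hoeffding kernel of $g_{x}$ is $h_{k}(x,\cdot)$, so $\binom{m-j}{r}P^{r}h_{k}(x,\cdot)^{2}\le P^{m-j}g_{x}^{2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

The last assertion follows from Lemma \ref{lem1} (i) and (iv). For the two inequalities it suffices, by Jensen's inequality, to fix $\omega$. By Lemma \ref{lem1} (i),
\begin{equation}
\sum_{t}\nu_{m}^{\omega}(t)h(Z_{t})-P^{m}h=\sum_{k=1}^{m}\binom{m}{k}W_{k},\qquad W_{k}=\sum_{t\in[T]^{k}}\nu_{k}^{\omega}(t)h_{k}(Z_{t}).
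\label{hoeffding}
\end{equation}
In a term of the expansion of Lemma \ref{lemA1}, call a cluster {\em isolated} if it forms a block by itself.

{\bf Step 1} (bias). Let $\nu_{k}^{\omega}(t)\ne0$. Apply Lemma \ref{lemA1} to the $k$ single dates, with $G=T/(32k)$. By degeneracy, every term with an isolated cluster integrates $h_{k}$ to zero. Every other term has norm at most $(Ce^{-\eta_{1}T_{*}/(32k)})^{k}$. Therefore $|\E[W_{k}]|\le C^{k}e^{-\eta_{1}T_{*}/32}\|h\|_{\infty}$. By (\ref{hoeffding}) and Lemma \ref{lemA2} (i), the bias is at most $C^{m}e^{-\eta_{1}T_{*}/32}|h|_{1}$. This gives (\ref{bias}) when $m\le\eta T_{*}$ and $\eta$ is small.

{\bf Step 2} (one cross moment). Let $s$ and $t$ be $k$-element sets of dates in the support of $\nu_{k}^{\omega}$, and let $G=T/(64k)$. Match a date of $s$ with a date of $t$ if they are less than $G$ apart. Since each set is $2G$-separated, a date has at most one match. The matched pairs and the unmatched dates form clusters as in Lemma \ref{lemA1}.

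Under (A2) let $D=\infty$ and $\rho^{D}=0$. Under (A2$'$) let $D=\lceil(\zeta+2)\log T/\log(1/\rho)\rceil$. Since $\lambda(\cdot)\le1$, in both cases
\begin{equation}
\Lambda:=\sum_{|d|\le D}\lambda(|d|)\le CT/T_{*},\qquad\text{where }\lambda(0)=1.
\label{Lambda}
\end{equation}
Put $\epsilon_{k}=\max\{e^{-\eta_{1}T_{*}/(64k)},\rho^{D}\}\le1$.

Consider the integral of $h_{k}(Z_{s})h_{k}(Z_{t})$ under one term of the expansion. It vanishes if an unmatched date is isolated, so suppose that none is. For an isolated pair at distance greater than $D$, degeneracy allows us to subtract $P^{2}$ from its law, which leaves a signed measure of norm at most $2\kappa\rho^{D}$. Call the remaining isolated pairs {\em good}. Let $\cG$ be the set of good pairs, $r=|\cG|$ and $j=k-r$.

The other $j$ dates of $s$ and $j$ dates of $t$ lie in at least $j$ clusters. Hence the signed measure on their coordinates has norm at most $C^{k}\epsilon_{k}^{j}$. Fix the values of those coordinates. The two factors $h_{k}$ then belong to $L_{0}^{2}(P)^{\otimes r}$, where $L^{2}_{0}(P)$ is the space of centered square integrable functions, and their norms are at most $M_{k,j}$. The law of a pair at distance $d$ defines a bilinear form on $L_{0}^{2}(P)$ of norm at most $\lambda(d)$, and such norms multiply under Hilbert tensor products. Summing over the at most $4^{k}$ terms,
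\begin{equation}
|\E[h_{k}(Z_{s})h_{k}(Z_{t})]|\le C^{k}\sum_{\cG}\epsilon_{k}^{j}M_{k,j}^{2}\prod_{(u,v)\in\cG}\lambda(|u-v|),
\label{cross}
\end{equation}
where $\cG$ ranges over all sets of matched pairs at distance at most $D$, and $j=k-|\cG|$.

{\bf Step 3} (summation). A triple $(s,t,\cG)$ is determined by $\cG$ and by the $j$ remaining dates of each of $s$ and $t$. The product in (\ref{cross}), summed over all sets of $r$ pairs, is at most $(T\Lambda)^{r}/r!$. The remaining dates can be chosen in at most $(T^{j}/j!)^{2}$ ways. Each of $s$ and $t$ has $k!$ orderings. Lemma \ref{lem1} (ii) and (\ref{Lambda}) now give
\begin{equation}
\binom{m}{k}^{2}\E[W_{k}^{2}]\le C^{k}(m)_{k}^{2}\sum_{j+r=k}\frac{\epsilon_{k}^{j}M_{k,j}^{2}}{T_{*}^{r}\,r!\,(j!)^{2}}.
\label{sum}
\end{equation}
The term $j=0$ equals $C^{k}(m)_{k}T_{*}^{-k}\binom{m}{k}P^{k}h_{k}^{2}$, which is at most $(Cm/T_{*})^{k}\Var_{P^{m}}(h)$.

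For $j\ge1$ use Lemma \ref{lemA2} (ii), together with $(m)_{k}^{2}/(m-j)_{r}\le m^{2j+r}$ and $1/j!\le e^{k}k^{-j}$. The term is then at most
\[
C^{k}(m/T_{*})^{r+2j}\{(T_{*}/k)^{2}\epsilon_{k}\}^{j}|h|_{2}^{2}.
\]
We have $(T_{*}/k)^{2}\epsilon_{k}\le C\epsilon_{k}'$, where $\epsilon_{k}'=\max\{e^{-\eta_{1}T_{*}/(128k)},T^{2}\rho^{D}\}\le1$. Since $m\le T_{*}$, (\ref{sum}) yields
\[
\binom{m}{k}^{2}\E[W_{k}^{2}]\le(C_{1}m/T_{*})^{k}\{\Var_{P^{m}}(h)+\epsilon_{k}'|h|_{2}^{2}\}.
\]
Take $\eta\le1/(4C_{1})$ and apply Minkowski's inequality to (\ref{hoeffding}). Its $L^{2}$ norm is at most
\[
2\{C_{1}(m/T_{*})\Var_{P^{m}}(h)\}^{1/2}+|h|_{2}\sum_{k\ge1}2^{-k}(\epsilon_{k}')^{1/2}.
\]
Because $k+T_{*}/k\ge2\sqrt{T_{*}}$, the square of the last sum is at most $C(e^{-\eta\sqrt{T_{*}}}+T^{2}\rho^{D})\le C\delta_{T}$. This proves (\ref{variance}). \qed

\subsection{Proof of Theorem \ref{thm2}}

We use Le Cam's two-point bound in the following form. Suppose two data laws differ by at most $1/2$ on every event and their parameters differ by $\Delta$. Then the two mean squared errors of any estimator sum to at least $\Delta^{2}/4$, so the minimax root mean squared error is at least $|\Delta|/3$.

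\begin{lemma}
\label{lemA3}
Let $\cZ,\cP,\varphi$ be as in the first sentence of Theorem \ref{thm2}, and let $R>\Ri(n,m)$. There are a kernel $h$ of order $m$ and a number $v$ such that, for all $P\in\cP$,
\[
|P^{m}h-v-\varphi(P)|\le43R,\qquad P^{m}h^{2}\le43nR^{2}.
\]
\end{lemma}

\begin{proof}
For probability measures $G_{1},G_{2},G_{3}$ on the compact set $\cP$, put $M_{l}=\int P^{m}dG_{l}(P)$. For continuous $h$ on $\cZ^{m}$, put
\[
J(h,G)=(M_{1}-M_{2})h-(G_{1}-G_{2})\varphi+(nR)^{-1}M_{3}h^{2}.
\]
This function is continuous and convex in $h$. It is continuous and affine in $G=(G_{1},G_{2},G_{3})$, which ranges over a weakly compact convex set. By the minimax theorem \citep{S58}, $\inf_{h}\sup_{G}J=\sup_{G}\inf_{h}J$.

Fix $G$ and let $\chi=\sup\{(M_{1}-M_{2})h:M_{3}h^{2}\le1\}$. Then $\inf_{h}J=-(G_{1}-G_{2})\varphi-nR\chi^{2}/4$, which is $-\infty$ if $\chi=\infty$. If $\chi<\infty$, the Riesz representation theorem shows that $M_{1}-M_{2}$ has a density with respect to $M_{3}$ whose $L^{2}(M_{3})$ norm is $\chi$.

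Let $\varepsilon=1/(1+\sqrt{n}\chi)$, $G'=(G_{2}+G_{3})/2$ and $G''=G'+\varepsilon(G_{1}-G_{2})/2$. Both are probability measures. The $\chi^{2}$ divergence of the one-individual law under $G''$ from that under $G'$ is at most $\varepsilon^{2}\chi^{2}/2\le1/(2n)$. For $n$ individuals it is at most $e^{1/2}-1<1$, so the two-point bound applies and gives $|(G_{1}-G_{2})\varphi|\le6R(1+\sqrt{n}\chi)$. Hence
\[
\inf_{h}J\le R\{6+6\sqrt{n}\chi-n\chi^{2}/4\}\le42R.
\]
So some $h$ has $\sup_{G}J\le43R$, and symmetrizing it does not increase $J$. Taking the $G_{l}$ to be point masses proves the lemma, with $v=P_{0}^{m}h-\varphi(P_{0})$ for any $P_{0}\in\cP$.
\end{proof}

Conditionally i.i.d. panels satisfy both (A2) and (A2$'$), which gives the first inequality of the theorem. For the second, let $m=\lfloor\eta T_{*}\rfloor$ and take $R,h,v$ from Lemma \ref{lemA3}.

In case (a), average $U_{T}h-v=U_{T}(h-v)$ over individuals. Here $|h-v|_{1}\le\|\varphi\|_{\infty}+43R$ and $|h|_{2}^{2}\le43nR^{2}$. Apply Theorem \ref{thm1} given $c_{i}$. The bias is at most $CR+Ce^{-\eta T_{*}}\|\varphi\|_{\infty}$, and the variance is at most $n^{-1}\E[(U_{T}h)^{2}]\le CR^{2}$.

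In case (b), average $U_{T}h'-v$, where $h'=h1\{|h|\le nR\}$. For $P\in\cP$ we have $|P^{m}(h-h')|\le P^{m}h^{2}/(nR)\le43R$. Also $|h'|_{1}\le|h'|_{2}\le nR$. Since $n\le1/\delta_{T}$, the bias is at most $86R+Ce^{-\eta T_{*}}nR\le CR$, and the variance is at most $Cn^{-1}(nR^{2}+\delta_{T}n^{2}R^{2})\le CR^{2}$.

In both cases let $R\downarrow\Ri(n,m)$. \qed

\subsection{Proof of Corollary \ref{cor1}}

We may assume $m=\lfloor\eta T\rfloor\ge1$. Let $\psi$ be $1$-Lipschitz on $[-1,1]$ with $\psi(0)=0$. By Jackson's theorem there is a polynomial $f$ of degree at most $m$ with $|f-\psi|\le C/m$ on $[-1,1]$. We can write $f(Qw)=Q^{m}h$ for a kernel $h$, and then $|h|_{1}\le C$. By (\ref{bias}), $|\E[U_{T}h]-\E[\psi(P_{i}w)]|\le C/T$ in each panel, while $\E[U_{T}h]$ is the same in both. Take the supremum over $\psi$. \qed

\section{Proofs for Sections \ref{sec: inference} and \ref{sec: examples}}

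\subsection{Proof of Lemma \ref{lem2}}

Let $O$ be the set of complex points within a small fixed distance of $\Theta\times\cA$. Let $\cH$ be the separable real Hilbert space of square integrable holomorphic functions on $O$ that are real at real points. Its complexification $\cH_{\mathbb{C}}$ consists of all square integrable holomorphic functions on $O$. On a smaller neighborhood, every derivative of an element is bounded by a constant times its norm.

Put $w(z)=\ell(z;\cdot,\cdot)\in\cH$ and $B=\sup_{z}\|w(z)\|$. Let $\cM$ be the set of $\mu\in\cH$ with $\|\mu\|\le B$ that have the property in (B2). Thus $\mu_{i}=P_{i}w\in\cM$. Define $F(\mu,\theta)=\max_{\alpha\in\cA}\mu(\theta,\alpha)$.

{\bf Step 1} (analyticity). Fix $(\mu^{\circ},\theta^{\circ})\in\cM\times\Theta$, with maximizer $\alpha^{\circ}$. The Hessian $H$ of $\mu^{\circ}$ in $\alpha$ at this point has eigenvalues at most $-2b$. By Cauchy's estimates we can choose $r_{1}\in(0,b)$ and then $r>0$, independently of $(\mu^{\circ},\theta^{\circ})$, with the following property. For $\mu\in\cH_{\mathbb{C}}$ and $\theta\in\mathbb{C}^{p}$ within $r$ of $\mu^{\circ}$ and $\theta^{\circ}$, the map $\alpha\mapsto\alpha-H^{-1}\nabla_{\alpha}\mu(\theta,\alpha)$ is a $\frac12$-contraction of the closed complex ball of radius $r_{1}$ around $\alpha^{\circ}$ into itself. Its fixed point $\alpha(\mu,\theta)$ is a uniform limit of holomorphic iterates, and so is holomorphic.

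For real $\mu$ and $\theta\in\Theta$ in these balls, (B2) implies that every maximizer satisfies $b\|\alpha-\alpha^{\circ}\|^{2}\le Cr$. For small $r$ it is therefore an interior stationary point in the ball, and equals $\alpha(\mu,\theta)$. So $F$ has the bounded holomorphic extension $\mu(\theta,\alpha(\mu,\theta))$ to these balls.

Let $F_{k}(\mu^{\circ},\theta)$ be the symmetric $k$-linear form in the Taylor series of $F(\cdot,\theta)$ at $\mu^{\circ}$. Cauchy's estimates and polarization give
\begin{equation}
\|\partial F_{k}(\mu^{\circ},\theta)\|\le C(e/r)^{k}.
\label{cauchy}
\end{equation}
By the envelope theorem,
\begin{equation}
F(\mu_{i},\theta)+F_{1}(\mu_{i},\theta)[w(z)-\mu_{i}]=\ell(z;\theta,\alpha_{i}(\theta)).
\label{envelope}
\end{equation}
In particular $\partial[\ell(z;\theta,\alpha_{i}(\theta))]$ is uniformly bounded.

{\bf Step 2} (the kernel). Let $m_{1}=\lfloor m/2\rfloor$ and $\hat{\mu}=m_{1}^{-1}\sum_{l\le m_{1}}w(z_{l})$. Let $\mu^{\circ}$ be the first element of a fixed dense sequence in $\cM$ with $\|\mu^{\circ}-\hat{\mu}\|<\dist(\hat{\mu},\cM)+1/m$. Let $K=\lceil\varepsilon m\rceil$, with $\varepsilon>0$ small. For each $1\le k\le K$, choose $k$ disjoint groups of $\lfloor m_{1}/k\rfloor$ indices above $m_{1}$, and let $\bar{w}_{k1},\dots,\bar{w}_{kk}$ be the averages of $w(z_{l})$ over them. Let $h_{\theta}$ be the symmetrization of
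\begin{equation}
\tilde{h}_{\theta}=1\{\|\mu^{\circ}-\hat{\mu}\|\le r/20\}\sum_{k=0}^{K}F_{k}(\mu^{\circ},\theta)[\bar{w}_{k1}-\mu^{\circ},\dots,\bar{w}_{kk}-\mu^{\circ}].
\label{kernel}
\end{equation}
Under i.i.d. sampling, symmetrization preserves means and does not increase $L^{2}$ norms.

{\bf Step 3} (the bounds). Let the $z_{l}$ be i.i.d. from any $Q$, and let $\mu=Qw$. By the bounded differences inequality, the event $\mathcal{E}=\{\|\hat{\mu}-\mu\|\le r/40\}$ fails with probability at most $Ce^{-\eta_{2}m}$. By (\ref{cauchy}), $|\partial\tilde{h}_{\theta}|\le C_{2}^{K+1}$. Neither $\eta_{2}$ nor $C_{2}$ depends on $\varepsilon$. So, for small $\varepsilon$, the complement of $\mathcal{E}$ contributes $O(e^{-\eta m})$ to first and second moments.

Condition on $z_{1},\dots,z_{m_{1}}$, and suppose that $\mathcal{E}$ holds and the indicator in (\ref{kernel}) equals one. Then $x=\|\mu-\mu^{\circ}\|\le r/10$. For small $\varepsilon$ and large $m$,
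\[
\E\|\bar{w}_{kl}-\mu^{\circ}\|^{2}\le x^{2}+Ck/m\le\{r/(2e)\}^{2}.
\]
By (\ref{cauchy}) and independence of the groups, the $k$-th term of $\partial\tilde{h}_{\theta}$ has conditional $L^{2}$ norm at most $C2^{-k}$. For $k\ge2$ it is also at most $C2^{-k}(x^{2}+k/m)$. The first bound proves (i).

Now let $Q=P_{i}$. Then $\mu\in\cM$, so $x\le2\|\hat{\mu}-\mu\|+1/m$ and $\E[x^{4}]\le C/m^{2}$. For large $m$ the indicator equals one on $\mathcal{E}$. There, the conditional mean of $\partial\tilde{h}_{\theta}$ is the Taylor polynomial of degree $K$ of $\partial F(\cdot,\theta)$ at $\mu^{\circ}$, evaluated at $\mu$. It differs from $\partial F(\mu,\theta)$ by at most $C10^{-K}$, which proves (ii).

On $\mathcal{E}$, the terms with $k\ge2$ have total $L^{2}$ norm $O(1/m)$, and the terms $k=0,1$ add up to
\[
\partial F(\mu,\theta)+\partial F_{1}(\mu,\theta)[\bar{w}_{11}-\mu]+O(x^{2}+x\|\bar{w}_{11}-\mu\|).
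\]
By (\ref{envelope}), $\partial\tilde{h}_{\theta}$ is thus within $C/m$ in $L^{2}$ of the average of $\partial[\ell(z_{l};\theta,\alpha_{i}(\theta))]$ over the group defining $\bar{w}_{11}$. Symmetrizing gives (iii). \qed

\subsection{Proof of Theorem \ref{thm3}}

Let $L_{i}(\theta)=T^{-1}\sum_{t}\ell(Z_{it};\theta,\alpha_{i}(\theta))$ and $R_{i}=\hat{\Phi}_{i}-L_{i}$. By the last assertion of Theorem \ref{thm1}, $\partial R_{i}(\theta)=U_{T}g$, where $g$ is the kernel in braces in Lemma \ref{lem2} (iii). That lemma gives $|g|_{2}\le C$, $|P_{i}^{m}g|\le Ce^{-\eta m}$ and $P_{i}^{m}g^{2}\le C/m^{2}$. Applying Theorem \ref{thm1} given $c_{i}$, uniformly in $\theta$,
\begin{equation}
\begin{aligned}
|\E[\partial R_{i}(\theta)]|&\le Ce^{-\eta m}=o\{(nT)^{-1/2}\},\\
\E[\{\partial R_{i}(\theta)\}^{2}]&\le C\{(mT_{*})^{-1}+\delta_{T}+e^{-\eta m}\}=o(1/T).
\end{aligned}
\label{remainder}
\end{equation}

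By Sobolev's inequality, the $C^{2}(\Theta)$ norm is bounded by a constant times the sum of the $L^{2}(\Theta)$ norms of the derivatives of order at most $p+3$. Hence $\E\|R_{i}\|_{C^{2}}^{2}\to0$. The $L_{i}$ are i.i.d. with mean $\Phi$ and bounded derivatives, so the same inequality gives $\E\|n^{-1}\sum_{i}L_{i}-\Phi\|_{C^{2}}^{2}\le C/n$. Therefore $n^{-1}\sum_{i}\hat{\Phi}_{i}\to\Phi$ in $C^{2}(\Theta)$ in probability. By (B3), $\tilde{\theta}\to\theta_{0}$ and $\hat{A}\to A$ in probability. The first order condition then gives
\begin{equation}
\tilde{\theta}-\theta_{0}=\{A^{-1}+o_{\Pr}(1)\}\,\frac{1}{n}\sum_{i=1}^{n}\{\bar{s}_{i}+\nabla R_{i}(\theta_{0})\}.
\label{foc}
\end{equation}
By (\ref{remainder}), $n^{-1}\sum_{i}\nabla R_{i}(\theta_{0})=o_{\Pr}\{(nT)^{-1/2}\}$.

The vectors $u_{i}=(d_{nT}/n)^{1/2}\bar{s}_{i}$ are i.i.d. with mean zero and covariance tending to $\Sigma$. Their fourth moments are bounded. This is immediate if $d_{nT}=n$. If $d_{nT}=nT$, it follows, given $c_{i}$, from the bound $CT^{2}$ for the fourth moment of a sum of $T$ bounded, centered, stationary, geometrically mixing variables \citep{Y80}; note that (A2) implies $\beta(k)\le\kappa^{2}\rho^{k}$. Lyapunov's theorem and (\ref{foc}) prove the first assertion. Also $n^{-1}\sum_{i}u_{i}^{\otimes2}\to\Sigma$ in probability.

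Let $\hat{u}_{i}=(d_{nT}/n)^{1/2}\nabla\hat{\Phi}_{i}(\tilde{\theta})$. Since $d_{nT}/n\le T$,
\[
\frac{1}{n}\sum_{i}\|\hat{u}_{i}-u_{i}\|^{2}\le\frac{2T}{n}\sum_{i}\|\nabla R_{i}(\theta_{0})\|^{2}+\frac{Cd_{nT}\|\tilde{\theta}-\theta_{0}\|^{2}}{n^{2}}\sum_{i}\|\hat{\Phi}_{i}\|_{C^{2}}^{2}=o_{\Pr}(1).
\]
Hence $d_{nT}\hat{\Sigma}_{nT}=n^{-1}\sum_{i}\hat{u}_{i}^{\otimes2}\to\Sigma$ in probability.

The bootstrap weights satisfy $\E\|\sum_{i}(w_{ni}-1)x_{i}\|^{2}\le\sum_{i}\|x_{i}\|^{2}$ for fixed vectors $x_{i}$. With Sobolev's inequality, this shows that $n^{-1}\sum_{i}w_{ni}\hat{\Phi}_{i}\to\Phi$ in $C^{2}(\Theta)$ under the joint law of data and weights. So (\ref{foc}) holds for $\tilde{\theta}^{*}$ with weights $w_{ni}$. By (\ref{remainder}), $n^{-1}\sum_{i}(w_{ni}-1)\nabla R_{i}(\theta_{0})=o_{\Pr}\{(nT)^{-1/2}\}$. Thus
\[
\sqrt{d_{nT}}(\tilde{\theta}^{*}-\tilde{\theta})=A^{-1}n^{-1/2}\sum_{i}(w_{ni}-1)u_{i}+o_{\Pr}(1).
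\]
Given the $u_{i}$, the sum consists of $n$ centered i.i.d. draws from their empirical distribution. Its covariance tends to $\Sigma$ and its fourth moment is $O_{\Pr}(1)$. Lyapunov's theorem along almost surely convergent subsequences, together with continuity of the limit distribution function, completes the proof. \qed

\subsection{Proof of Proposition \ref{prop1}}

Let $d=\lceil5\sqrt{T}\rceil$, $\cZ=\mathbb{F}_{2}^{d}$ and $m=\lceil C_{0}T/\log T\rceil$. Let $h$ be the indicator that $z_{1},\dots,z_{m}$ span $\cZ$, and let $\varphi(P)=P^{m}h$. Averaging $h$ over individuals shows that $\Ri(n,m)\le n^{-1/2}$.

Put $q=T^{-1/2}$ and $D=\lfloor\log T/\{4\log(1/\rho)\}\rfloor$. For a subspace $E\subset\cZ$, let $Z_{t}=\sum_{s=t-D+1}^{t}\xi_{s}X_{s}$, where the $\xi_{s}$ are Bernoulli$(q)$, the $X_{s}$ are uniform on $E$, and all are independent. Then $\beta(k)=0$ for $k\ge D$. Replacing $(\xi_{s},X_{s})_{s\le0}$ by an independent copy changes $(Z_{t})_{t\ge1}$ with probability at most $2qD$. So, for $k<D$ and large $T$, $\beta(k)\le2qD\le T^{-1/4}\le\rho^{k}$. Thus (A2$'$) holds.

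In the first panel let $E=\cZ$ for everyone. With probability $1-(1-q)^{D}\ge qD/2$, some $\xi_{s}$ in the sum is nonzero, and then $Z_{t}$ is uniform on $\cZ$. A union bound over hyperplanes gives $\varphi(P_{i})\ge1-2^{d}e^{-mqD/4}\ge3/4$ if $C_{0}$ is large. In the second panel let each individual's $E$ be an independent, uniformly chosen hyperplane. Then $\varphi(P_{i})=0$.

An individual's data are the same function, in both panels, of the $\xi_{s}$ and of $J$ vectors $X_{s}$, where $J$ is binomial$(T+D-1,q)$. Given $J$, these vectors are linearly dependent with probability at most $2^{J-d+1}$ in either panel. Given also that they are linearly independent, they are uniform on such $J$-tuples in both panels, by invariance under invertible linear maps. The two laws of the full panel therefore differ on any event by at most
\[
n\E[2^{J-d+1}]\le n2^{1-d}e^{2\sqrt{T}}\le1/2
\]
for $n\le2^{\sqrt{T}}$ and large $T$. The two-point bound gives $\Rd(n,T)\ge1/4$. \qed

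\subsection{Proof of Proposition \ref{prop2}}

Let $\varepsilon=1/\{2(T+1)\}$ and $x_{j}=1/4+j\varepsilon$ for $0\le j\le T+1$. The first distribution gives mass $2^{-T}\binom{T+1}{j}$ to $x_{j}$ for even $j$, and the second does so for odd $j$. Their difference is a finite difference of order $T+1$. They therefore have the same first $T$ moments, and so give the same law to the data. The values of $\theta_{0}$ differ by
\[
2^{-T}\sum_{j=0}^{T+1}(-1)^{j}\binom{T+1}{j}\frac{1}{x_{j}}=\frac{2^{-T}(T+1)!\,\varepsilon^{T+1}}{\prod_{j}x_{j}}\ge(4e)^{-T-1}.
\]
Any estimator has root mean squared error at least half of this under one of the two distributions. \qed

\end{document}
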